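\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\frC{\mathfrak{C}}
\newcommand\frb{\mathfrak{b}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frk{\mathfrak{k}}
\newcommand\frl{\mathfrak{l}}
\newcommand\frakm{\mathfrak{m}}
\newcommand\frs{\mathfrak{s}}
\newcommand\frt{\mathfrak{t}}
\newcommand\fru{\mathfrak{u}}
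\newcommand\sH{\mathsf{H}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Perf{\operatorname{Perf}}
\newcommand\QCoh{\operatorname{QCoh}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\HH{\operatorname{HH}}
\newcommand\SL{\mathrm{SL}}
\newcommand\der{\mathrm{der}}
\newcommand\scn{\mathrm{sc}}
\newcommand\rs{\mathrm{rs}}
\newcommand\isom{\stackrel{\sim}{\to}}
\newcommand\sss{\subsubsection}

\title{Functions on the commuting stack via transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li, Nadler and Yun obtained a formula for the dg algebra of functions on the derived commuting stack of a complex reductive group from a calculation in the cocenter of an affine Hecke category. We give a short, unconditional proof of their formula, for all connected reductive groups and all components of the stack. It uses neither Langlands duality nor constructible sheaves. The main tool is the transfer in Hochschild homology along a partial Grothendieck--Springer map. We also recover the reducedness of the ring of invariant functions on the commuting scheme, and prove the Lie algebra versions of the formula in derived form.
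\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper gives a direct proof of the formula of Li--Nadler--Yun \cite{LNY} for functions on the derived commuting stack, stated below as Theorem~\ref{thm:intro main}. The original proof takes place on the other side of Langlands duality. It assumes a universal monodromic form of Bezrukavnikov's equivalence, constructs a semi-orthogonal decomposition of the cocenter of the affine Hecke category, and computes the endomorphisms of a Whittaker object by generalized Springer theory. Our proof stays on the commuting stack and needs no such assumption. The automorphic theorems of \cite{LNY}, which are of interest in their own right, are neither used nor reproved here.

We first fix notation and state the results, and then explain the argument. Earlier work is discussed in Remarks~\ref{rem:history} and~\ref{rem:credit}.

\subsection{Background}

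Throughout, $G$ is a connected reductive group over $\CC$. It is the group denoted $G^\vee$ in \cite{LNY}.

\sss{Commuting stacks}
For a linear algebraic group $K$, let
\[
\cC_K=(K\times K)\times_K\{1\}
\]
be the derived fiber of the commutator map. It is an affine derived scheme, whose classical truncation is the commuting scheme $\frC_K$. The \emph{commuting stack} is the quotient $Z^2_K=\cC_K/K$ by conjugation. Being the stack of $K$-local systems on $S^1\times S^1$, it is the derived loop space of the adjoint quotient, naturally in $K$:
\begin{equation}\label{eq:loop}
Z^2_K\simeq\cL(K/K).
\end{equation}

\sss{Components}\label{sss:components}
Let $G^\scn$ be the simply-connected cover of the derived group $G^\der$. Given $x,y\in G$, lift their images in the adjoint group to $G^\scn$ and take the commutator there. This defines a morphism $G\times G\to G^\scn$. Its value on a commuting pair lies in the finite central subgroup $\pi_1(G^\der)=\ker(G^\scn\to G)$, and we call this value the \emph{type} of the pair. Hence there is a decomposition into open and closed substacks
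\[
Z^2_G=\coprod_{c\in\pi_1(G^\der)}Z^2_G(c).
\]

Choose a commuting pair of semisimple elements of type $c$, and a maximal torus $S_c$ of its centralizer. Following \cite{BFM} and \cite{LNY}, put
\[
L_c=C_G(S_c),\qquad T_c=L_c/L_c^\der,\qquad W_c=N_G(L_c)/L_c .
\]
Such pairs exist, and these data are independent of the choices up to conjugacy (Proposition~\ref{p:pairs}). For $c=1$ we get a maximal torus $T$ and its Weyl group $W$.

\subsection{Main results}

For a vector space $V$, write $V[-1]=\Spec\Sym(V^*[1])$.

\begin{theorem}[See Theorem~\ref{thm:main}]\label{thm:intro main}
For any connected reductive group $G$ over $\CC$, there are equivalences of commutative dg algebras
\[
\cO(Z^2_G)\simeq\bigoplus_{c\in\pi_1(G^\der)}\cO(Z^2_{T_c})^{W_c}\simeq\bigoplus_{c\in\pi_1(G^\der)}\cO(T_c\times T_c\times\frt_c[-1])^{W_c}.
\]
\end{theorem}

On the summand $c=1$, the first equivalence is restriction to the maximal torus. For simply-connected $G^\der$ there is no other summand, and the formula is a conjecture of Berest--Ramadoss--Yeung \cite[Conjecture 1]{BRY}.

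\begin{cor}[See Corollary~\ref{c:classical}]\label{c:intro classical}
There is an isomorphism $\cO(\frC_G)^G\simeq\bigoplus_c\cO(T_c\times T_c)^{W_c}$. In particular, the ring $\cO(\frC_G)^G$ has no nonzero nilpotents.
\end{cor}

Let $\cC_{\frg,G}$ and $\cC_\frg$ be the derived zero fibers of the maps $\frg\times G\to\frg$, $(X,g)\mapsto\Ad_gX-X$, and $\frg\times\frg\to\frg$, $(X,Y)\mapsto[Y,X]$.

\begin{theorem}[See Section~\ref{s:lie}]\label{thm:intro lie}
Restriction to the maximal torus gives equivalences
\begin{enumerate}
\item $\cO(\cC_{\frg,G})^G\isom\cO(\frt\times T\times\frt[-1])^W$;
\item $\cO(\cC_\frg)^G\isom\cO(\frt\times\frt\times\frt[-1])^W$.
\end{enumerate}
\end{theorem}

In degree zero these are the Lie algebra statements of \cite{LNY}. Part (2) was conjectured in \cite{BFPRW}.

\begin{remark}\label{rem:history}
The invariant functions on the reduced commuting variety of $\frg$ were determined by Joseph \cite{Jo}. The absence of nilpotent invariants was proved in type $A$ in \cite{GG,Va,Do}, for symplectic Lie algebras in \cite{CN}, and for orthogonal ones in \cite{SXX}. The first treatment of all types is \cite{LNY}. A monoidal equivalence of the kind assumed there has since been constructed by Dhillon and Taylor \cite{DT}.

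In a recent preprint, Sempliner and Yang \cite{SY} use Zhu's categorical local Langlands functor to show that the classical commuting schemes are themselves normal and Cohen--Macaulay. That statement is stronger than the reducedness in Corollary~\ref{c:intro classical}, and our method does not recover it. We know of no earlier proof of Theorem~\ref{thm:intro main} for general $G$ that avoids Langlands duality.
\end{remark}

\subsection{Idea of the proof}

Fix $c$, and let $P$ be a parabolic subgroup with Levi factor $L=L_c$. We compare $Z^2_G(c)$ with its preimage $Z^2_P(c)$ in $Z^2_P$. Functions on the preimage are easy to compute. A weight argument replaces $P$ by $L$, and the pairs of type $c$ in $L$ are rigid modulo the center. The answer is $\cO(T_c\times T_c\times\frt_c[-1])$, which is torsion-free over $\cO(T_c\times T_c)$. The theorem is also easy to check where the first element of the pair is regular semisimple.

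The difficulty is to pass from this open locus to the whole stack. For this we use that $P/P\to G/G$ is a proper map of \emph{smooth} stacks. Its pushforward functor preserves perfect complexes, and so acts on Hochschild homology, which by \eqref{eq:loop} is the ring of functions on the commuting stack. The resulting transfer sends $1$ to a function which generically counts the fixed points of a commuting pair on $G/P$. This function is a unit on $Z^2_G(c)$. Hence functions on $Z^2_G(c)$ form a direct summand of the $W_c$-invariant functions on $Z^2_P(c)$. The complementary summand is torsion-free and generically zero, so it vanishes.

\begin{remark}\label{rem:credit}
Splitting a restriction map by integration over a flag variety is an old device in topology; see Atiyah \cite{At} and Becker--Gottlieb \cite{BG}. The formalism of Hochschild homology, loop spaces and traces in Section~\ref{s:transfer} is that of \cite{TV,BFN,BN}. Section~\ref{s:pairs} adapts the arguments of Borel--Friedman--Morgan \cite[\S4]{BFM} from compact to complex groups. For a Borel subgroup $B$, versions of the map $Z^2_B\to Z^2_G$ appear in Ginzburg's work on the isospectral commuting variety \cite{Gi}, in coherent Springer theory \cite{BCHN}, and in Goyal's degree formula \cite{Go}. Our contribution is the observation that the transfer and the weight argument together reduce the theorem to the regular semisimple locus.
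\end{remark}

\subsection{Conventions}

We work over $\CC$, and ``point'' means $\CC$-point. Fiber products and functors on quasi-coherent sheaves are derived. For a derived stack $\cX$, we write $\cO(\cX)=R\Gamma(\cX,\cO_\cX)$ and denote its cohomology ring by
\[
\sH(\cX)=H^*\cO(\cX).
\]
If a possibly disconnected reductive group $K$ acts on an affine derived scheme $X$, then $\sH(X/K)=\sH(X)^K$.

Lie algebras are denoted by gothic letters. We put $[x,y]=xyx^{-1}y^{-1}$, and write $\frk^{x,y}$ for the vectors in $\frk$ fixed by $\Ad_x$ and $\Ad_y$. A pair is \emph{semisimple} if both of its elements are. For a subgroup $K\subset G$, we write $Z^2_K(c)$, $\cC_K(c)$ and $\frC_K(c)$ for the preimages of $Z^2_G(c)$.

\section{Transfer for functions on loop spaces}\label{s:transfer}

In this section we construct the transfer map. The material is formal and known \cite{TV,BFN,BN}; we include the arguments for the properties that we use.

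\subsection{Hochschild homology}

\sss{Coends}
Let $\cA$ be a small dg category, and let $F$ be a dg functor from $\cA^{op}\otimes\cA$ to a cocomplete dg category. Its homotopy coend $\int^EF(E,E)$ is computed by the cyclic bar construction. A map from the coend to an object $V$ amounts to a map of $\cA$-bimodules $\Hom(E',E)\to\Hom(F(E,E'),V)$.

The Hochschild complex is $\HH(\cA)=\int^E\Hom(E,E)$. It is functorial in $\cA$, and equivalent functors induce the same map on its cohomology. There is a natural shuffle product $\HH(\cA)\otimes\HH(\cA')\to\HH(\cA\otimes\cA')$. The identity of an object $E$ defines a class $[E]$ of degree zero, and a functor $\Phi$ sends $[E]$ to $[\Phi(E)]$.

\sss{Quotient stacks}
Let $\cX=X/K$, where an affine algebraic group $K$ acts linearly on a quasi-projective variety $X$. We use the following results of Ben-Zvi--Francis--Nadler \cite[\S3.3 and Theorem 1.2]{BFN}. The category $\QCoh(\cX)$ is compactly generated, and its compact objects are the perfect complexes. Moreover, sending a kernel to its integral transform identifies $\QCoh(\cX\times\cX)$ with the category of $\CC$-linear colimit-preserving endofunctors of $\QCoh(\cX)$.

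The loop space is $\cL\cX=\cX\times_{\cX\times\cX}\cX$. Its points are represented by pairs $(x,g)\in X\times K$ with $gx=x$.

\begin{lemma}\label{l:HH}
There is an equivalence $\HH(\Perf\cX)\simeq\cO(\cL\cX)$ with the following properties on cohomology.
\begin{enumerate}
\item It commutes with pullback along maps between such stacks.
\item It takes the product induced by $\otimes$ to the product of functions.
\item It takes $[\cO_\cX]$ to $1$, and $[E]$ to a function whose value at $(x,g)$ is the trace of $g$ on the fiber $E_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the diagonal of $\cX$. For perfect $E$ and $E'$, duality and adjunction give
\[
\Hom(E',E)\simeq\Hom(E^\vee\otimes E',\cO_\cX)\simeq\Hom(E^\vee\boxtimes E',\Delta_*\cO_\cX).
\]
This defines a map $\epsilon:\int^EE^\vee\boxtimes E\to\Delta_*\cO_\cX$. On integral transforms, $\epsilon$ is the evaluation map $\int^E\Hom(E,V)\otimes E\to V$. This is an equivalence for perfect $V$ by the Yoneda lemma, and hence for all $V$ by passing to colimits. So $\epsilon$ is an equivalence. Now apply the colimit-preserving functor $R\Gamma(\cX,\Delta^*(-))$. The source of $\epsilon$ becomes $\HH(\Perf\cX)$, and by base change the target becomes $\cO(\cL\cX)$.

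Pullbacks and external products are symmetric monoidal, so they preserve duals and evaluation pairings, and are therefore compatible with $\epsilon$. This gives (1). It also gives (2), since on both sides the product is the external product followed by pullback along the diagonal. Applying (1) to $\cX\to\Spec\CC$ shows that $[\cO_\cX]$ goes to $1$. Finally, a point $(x,g)$ of $\cL\cX$ consists of two identifications of $x$ with itself which differ by $g$. The value of $[E]$ there is coevaluation along one followed by evaluation along the other, which is the trace of $g$ on $E_x$.
\end{proof}

\subsection{The transfer map}

\begin{prop}\label{p:transfer}
Let $f:Y\to X$ be a proper equivariant map of smooth quasi-projective varieties with linear $K$-actions. Put $\cX=X/K$ and $\cY=Y/K$. There is a map of graded $\sH(\cL\cX)$-modules
\[
\tau:\sH(\cL\cY)\to\sH(\cL\cX)
\]
with the following property. If $f$ is \'etale over a neighborhood of $x$, then the value of $\tau(1)$ at $(x,g)$ is the number of fixed points of $g$ on the finite set $f^{-1}(x)$.
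\end{prop}

\begin{proof}
Since $f$ is proper and $X$ is smooth, $f_*$ sends $\Perf\cY$ to $\Perf\cX$. Using Lemma~\ref{l:HH}, define $\tau$ to be the induced map on Hochschild homology. The projection formula
\[
f_*(f^*E\otimes F)\simeq E\otimes f_*F
\]
is an equivalence of functors $\Perf\cX\otimes\Perf\cY\to\Perf\cX$. On shuffle products it gives $\tau((\cL f)^*a\cdot b)=a\cdot\tau(b)$, which is the asserted linearity. We have $\tau(1)=[f_*\cO_\cY]$. If $f$ is \'etale over a neighborhood of $x$, the fiber of $f_*\cO_\cY$ at $x$ is the permutation representation on $f^{-1}(x)$, and Lemma~\ref{l:HH}(3) applies.
\end{proof}

\section{Semisimple commuting pairs}\label{s:pairs}

In this section we describe the commuting pairs of type $c$ in $L_c$. The results are the complex analogues of those in \cite[\S4]{BFM}.

\subsection{Simply-connected groups}

\begin{lemma}\label{l:sc}
Let $K$ be a simply-connected semisimple group, and let $c\in K$ be central.
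\begin{enumerate}
\item There is a semisimple pair $(x,y)$ in $K$ with $[x,y]=c$.
\item If some such pair has $\frk^{x,y}=0$, then $K$ is a product of groups $\SL_n$, and the component of $c$ in each factor $\SL_n$ is a primitive $n$-th root of unity.
\item For $K$ and $c$ as in the conclusion of (2), all pairs in $K$ with commutator $c$ are conjugate. They are semisimple, $x$ is regular, and $\frk^{x,y}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $K$ is almost simple. For a maximal torus $H\subset K$, let $\mathbf e:X_*(H)\otimes\RR\to H$ be the exponential map with kernel $X_*(H)$. If $\mathbf e(\lambda)=c$, then all roots are integral on $\lambda$, so translation by $\lambda$ permutes the alcoves.

(1) Choose such a $\lambda$, and let $a$ be the barycenter of an alcove. Then $a-\lambda$ is also the barycenter of an alcove, so it lies in the orbit of $a$ under the affine Weyl group. Thus $x=\mathbf e(a)$ satisfies $yxy^{-1}=c^{-1}x$ for some $y\in N_K(H)$. Then $[x,y]=c$, and $y$ is semisimple because a power of it lies in $H$.

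(2) A semisimple automorphism of a connected reductive group preserves a Borel subgroup and a maximal torus in it \cite[Theorem 7.5]{St}, and so fixes the sum of the positive coroots. Apply this to the action of $y$ on $C_K(x)^\circ$. As $\frk^{x,y}=0$, this group has no roots, so it is a maximal torus $H$, and it contains $x$. The element $y$ normalizes $H$, and its image $w$ in the Weyl group has no nonzero fixed vector.

Since $1-w$ is an isogeny of $H$ and $x\,w(x)^{-1}=c$, the element $x$ has finite order. It is regular, so $x=\mathbf e(a)$ with $a$ inside an open alcove. Put $\lambda=a-wa$, so that $\mathbf e(\lambda)=c$. The isometry $v\mapsto wv+\lambda$ permutes the alcoves and has $a$ as its only fixed point. It therefore preserves the alcove of $a$. It is transitive on the vertices of that alcove, since the barycenters of two orbits would be two distinct fixed points. Hence the affine Coxeter graph of $K$ is vertex-transitive. Outside type $A$ this graph is a tree with at least three vertices, so $K=\SL_n$. Now $w$ must be an $n$-cycle, and the eigenvalues of $x$ have the form $z,cz,\dots,c^{n-1}z$. They are distinct, so $c$ is primitive.

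(3) Let $[x,y]=c$ in $\SL_n$, and let $v$ be an eigenvector of $x$ with eigenvalue $z$. Then $y^iv$ has eigenvalue $c^iz$. So $v,yv,\dots,y^{n-1}v$ is a basis, and $y^nv=z'v$ for a scalar $z'$. The equations $\det x=\det y=1$ determine $z^n$ and $z'$. Every $n$-th root of $z^n$ is an eigenvalue of $x$, so we may choose $z$ independently of the pair. The matrices of $x$ and $y$ in this basis are then independent of the pair, and the remaining assertions can be read off from them.
\end{proof}

\subsection{The Levi subgroup of a component}

Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with simple roots $\{\alpha_i\}_{i\in I}$. For $J\subset I$, let $L_J$ be the standard Levi subgroup, and let $L_J^\scn\subset G^\scn$ be the subgroup generated by the root groups of $\pm\alpha_j$, $j\in J$. It is the simply-connected cover of $L_J^\der$, and has maximal torus $\prod_{j\in J}\alpha_j^\vee(\Gm)$. Any pair in $L_J$ has the form
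\begin{equation}\label{eq:split}
(s\bar x,t\bar y),\qquad s,t\in Z(L_J)^\circ,\quad x,y\in L_J^\scn,
\end{equation}
where the bar denotes the image in $G$. It is a commuting pair of type $c\in\pi_1(G^\der)$ if and only if $[x,y]=c$.

Now fix $c$. Write it uniquely as $c=\prod_{i\in I}\alpha_i^\vee(z_i)$ in $G^\scn$, and put
\[
I_c=\{i\in I: z_i\ne1\},\qquad L=L_{I_c},\qquad S=Z(L)^\circ .
\]

\begin{prop}\label{p:pairs}
\leavevmode
\begin{enumerate}
\item Given a semisimple commuting pair of type $c$ and a maximal torus $S'$ of its centralizer, some element of $G$ conjugates $S'$ to $S$ and the pair into $L$.
\item The commuting pairs of type $c$ in $L^\der$ form a single nonempty $L^\der$-conjugacy class. If $(x_c,y_c)$ is one of them, then it is semisimple, $x_c$ is regular in $L$, and $\frl^{x_c,y_c}=\frs$.
\item The points of $\frC_L(c)$ are the $L$-conjugates of the pairs $(sx_c,ty_c)$ with $s,t\in S$.
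\item The closure of every $G$-orbit in $\frC_G(c)$ meets $\frC_L(c)$.
\end{enumerate}
In particular, we may take $S_c=S$ and $L_c=L$ in Section~\ref{sss:components}.
\end{prop}

\begin{proof}
(1) After conjugation, $C_G(S')$ is a standard Levi subgroup $L_J$. It contains the pair, and $S'=Z(L_J)^\circ$ by maximality. The centralizer of the pair in $L_J^\der$ is reductive. By maximality again it contains no nontrivial torus, so it is finite. Write the pair as in \eqref{eq:split}. Then $c\in L_J^\scn$, so $I_c\subset J$, and Lemma~\ref{l:sc}(2) applies to $L_J^\scn$. In $\SL_n$, a scalar matrix $\zeta$ equals $\prod_{i=1}^{n-1}\alpha_i^\vee(\zeta^i)$, and no factor is trivial when $\zeta$ is primitive. Hence $J=I_c$.

(2), (3) By Lemma~\ref{l:sc}(1) for $G^\scn$, a semisimple commuting pair of type $c$ exists. By the proof of (1), $c$ is then a commutator in $L^\scn$, and Lemma~\ref{l:sc}(3) applies to $L^\scn$. Both assertions now follow from \eqref{eq:split}.

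(4) Let $x=x_sx_u$ and $y=y_sy_u$ be the Jordan decompositions of a commuting pair. The commuting unipotent elements $x_u,y_u$ lie in the unipotent radical of a Borel subgroup of the reductive group $C_G(x_s,y_s)^\circ$. So a cocharacter of that group contracts both to $1$, and $(x_s,y_s)$ lies in the orbit closure of $(x,y)$. It has the same type, since the type is locally constant. Now apply (1).
\end{proof}

\section{Functions on the commuting stack}\label{s:main}

In this section we prove Theorem~\ref{thm:intro main}. We keep $c$, $L$ and $S$ as above. Let $P=LU$ be the standard parabolic subgroup with Levi factor $L$, and put
\[
N=N_G(L),\qquad M=\frC_L(c).
\]
The inclusion $L\subset G$ and the projection $L\to T_c$ give a correspondence
\[
Z^2_G(c)\xleftarrow{\ p\ }\cC_L(c)/N\xrightarrow{\ q\ }\cC_{T_c}/W_c .
\]
We will show that both maps induce equivalences on functions.

\subsection{The Levi subgroup}

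For any linear algebraic group $K$, differentiating the conjugation action and the commutator map shows that the tangent complex of $Z^2_K$ at $(x,y)$ is
\begin{equation}\label{eq:tangent}
\frk\xrightarrow{\ (1-\Ad_x,\ 1-\Ad_y)\ }\frk\oplus\frk\xrightarrow{\ (\xi,\eta)\mapsto(1-\Ad_y)\xi-(1-\Ad_x)\eta\ }\frk .
\end{equation}
This is the Koszul complex of the commuting operators $1-\Ad_x$ and $1-\Ad_y$.

For the torus $T_c$ the commutator map is constant, so $\cC_{T_c}=T_c\times T_c\times\Omega$ with $\Omega=\{1\}\times_{T_c}\{1\}$. The ring $\sH(\Omega)$ is the exterior algebra on $\frt_c^*$, placed in degree $-1$. Choosing a $W_c$-stable space of cocycles representing $\frt_c^*$ in the bar complex, we get a $W_c$-equivariant equivalence $\Sym(\frt_c^*[1])\simeq\cO(\Omega)$ of commutative dg algebras. Since $T_c$ acts trivially on $\cC_{T_c}$, it follows that
\begin{equation}\label{eq:torus}
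\cO(\cC_{T_c}/W_c)\simeq\cO(Z^2_{T_c})^{W_c}\simeq\cO(T_c\times T_c\times\frt_c[-1])^{W_c}.
\end{equation}

\begin{lemma}\label{l:levi}
The scheme $M$ is smooth and irreducible, and pullback along $L\to T_c$ gives an isomorphism
\[
\cO(T_c\times T_c)\otimes\sH(\Omega)\isom\sH(Z^2_L(c)).
\]
In particular, $q$ induces an equivalence on functions.
\end{lemma}

\begin{proof}
Regard the commutator as a map $\mu:L\times L\to L^\der$. At a point $(x,y)\in M$, the cokernel of $d\mu$ is the space of coinvariants of $x$ and $y$ on $\frl^\der$, by \eqref{eq:tangent}. It vanishes by Proposition~\ref{p:pairs}(2),(3). So $\mu$ is smooth along $M$, and $M$ is smooth. It is irreducible, being an image of $L\times S\times S$.

The map $M\to T_c\times T_c$ is equivariant for translations by $S\times S$, which are transitive on the target. By Proposition~\ref{p:pairs}(2), its fiber over $(1,1)$ is a single $L$-orbit, and hence so is every fiber. Thus $\Spec\cO(M)^L\to T_c\times T_c$ is a bijective morphism of irreducible complex varieties with smooth target. By Zariski's main theorem,
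\[
\cO(M)^L=\cO(T_c\times T_c).
\]

Since $L\to T_c$ is flat with kernel $L^\der$, we have $L^\der\times_L\{1\}=\Omega$. So the composite $\cC_L\to\cC_{T_c}\to\Omega$ is a base change of $\mu$, and it is flat on $\cC_L(c)$. This means that
\[
\cO(M)\otimes\sH(\Omega)\isom\sH(\cC_L(c)).
\]
Taking $L$-invariants gives the isomorphism. Taking $W_c$-invariants then gives the last assertion.
\end{proof}

\subsection{The parabolic subgroup}

\begin{lemma}\label{l:parabolic}
Restriction along $L\subset P$ gives an isomorphism $\sH(Z^2_P(c))\isom\sH(Z^2_L(c))$.
\end{lemma}

\begin{proof}
The map $Z^2_L\to Z^2_P$ preserves types, so it suffices to treat all types at once. Choose a cocharacter of $S$ whose weights on $\fru^*$ are negative. The cohomology of a rational $P$-module $V$ is computed by the bounded complex $(\Lambda^\bullet\fru^*\otimes V)^L$. If all weights of $V$ are negative, this complex is zero. As $P$ has finite cohomological dimension, any complex of such modules also has zero $P$-cohomology.

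The algebra $\cO(\cC_P)=\cO(P^2)\otimes_{\cO(P)}\CC$ is computed by the bar complex. Its term in degree $-n$ is $\cO(P^{n+2})$, with $P$ acting by conjugation. It surjects onto the bar complex for $L$. Since $P\cong L\times\fru$ as a variety with $S$-action, the kernel of this surjection is exactly the part of negative weight. This is a complex of $L$-modules. Thus in $(\Lambda^\bullet\fru^*\otimes\cO(\cC_P))^L$ only $\Lambda^0\fru^*$ and the weight zero part of $\cO(\cC_P)$ contribute, and restriction identifies this complex with $\cO(\cC_L)^L$.
\end{proof}

\subsection{The regular semisimple locus}

Let $r=\dim T$, and let $\delta(x)$ be the coefficient of $t^r$ in $\det(t+1-\Ad_x\mid\frg)$. The nonvanishing locus of $\delta\in\cO(G)^G$ is the set $G^\rs$ of regular semisimple elements. We view $\delta$ as a function of the first element of a pair, and mark its nonvanishing locus by the superscript $\rs$.

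Let $K$ be $L$ or $P$. An element $x\in K\cap G^\rs$ lies in a maximal torus of $K$, which must be $C_G(x)^\circ$. Therefore
\begin{equation}\label{eq:invertible}
1-\Ad_x\text{ is invertible on }\frg/\frk .
\end{equation}

\begin{lemma}\label{l:generic}
The open set $M^\rs$ is nonempty, and $p$ restricts to an isomorphism $\cC_L(c)^\rs/N\isom Z^2_G(c)^\rs$.
\end{lemma}

\begin{proof}
We may assume $x_c\in T$. No root of $L$ takes the value $1$ on $Sx_c$, since $x_c$ is regular in $L$. The other roots of $G$ are nonconstant on $Sx_c$. So $(sx_c,y_c)\in M^\rs$ for general $s\in S$.

For the second assertion, it suffices to show that the map of derived schemes
\[
G\times^N\cC_L(c)^\rs\to\cC_G(c)^\rs
\]
is \'etale and bijective on points. By \eqref{eq:tangent}, the cone of the map of tangent complexes at $(x,y)\in M^\rs$ is the Koszul complex of $1-\Ad_x$ and $1-\Ad_y$ on $\frg/\frl$. It is acyclic by \eqref{eq:invertible}, so the map is \'etale.

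If $(x,y)\in\frC_G(c)^\rs$, then a power of $y$ lies in the torus $C_G(x)^\circ$, so $y$ is semisimple. Surjectivity follows from Proposition~\ref{p:pairs}(1). If $(x,y)\in M^\rs$, then $\frg^{x,y}=\frl^{x,y}=\frs$. So an element of $G$ that conjugates one point of $M^\rs$ to another normalizes $S$, and hence lies in $N$. This is injectivity.
\end{proof}

\subsection{Proof of the formula}

In view of \eqref{eq:torus}, Theorem~\ref{thm:intro main} is the sum over $c$ of the following statement.

\begin{theorem}\label{thm:main}
Pullback along $p$ and $q$ gives equivalences of commutative dg algebras
\[
\cO(Z^2_G(c))\xrightarrow{\ \sim\ }\cO(\cC_L(c)/N)\xleftarrow{\ \sim\ }\cO(\cC_{T_c}/W_c).
\]
\end{theorem}

\begin{proof}
Lemma~\ref{l:levi} treats $q$. As $p^*$ is a map of commutative dg algebras, it remains to show that it is an isomorphism on cohomology. Using Lemmas~\ref{l:parabolic} and~\ref{l:levi}, put
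\[
A=\sH(Z^2_G(c)),\qquad R=\sH(Z^2_P(c))=\sH(Z^2_L(c))=\cO(T_c\times T_c)\otimes\sH(\Omega).
\]
The restriction map $A\to R$ is $p^*:A\to R^{W_c}$ followed by the inclusion.

\emph{Step 1: the transfer.} The map $P/P\to G/G$ is the quotient by $G$ of the projective map of smooth varieties
\[
f:\{(x,gP)\in G\times G/P:\ xgP=gP\}\to G .
\]
The tangent complex of $K/K$ at $x$ is $1-\Ad_x:\frk\to\frk$, so $f$ is \'etale over $G^\rs$ by \eqref{eq:invertible}. Proposition~\ref{p:transfer} and \eqref{eq:loop} give an $\sH(Z^2_G)$-linear map $\sH(Z^2_P)\to\sH(Z^2_G)$. It commutes with the idempotent cutting out $Z^2_G(c)$, so it restricts to an $A$-linear map
\[
\tau:R\to A .
\]
The element $e=\tau(1)$ lies in $A^0=\cO(\frC_G(c))^G$. For $x\in G^\rs$, its value $e(x,y)$ is the number of common fixed points of $x$ and $y$ on $G/P$.

\emph{Step 2: $e$ is a unit.} A pair in $M$ fixes the base point of $G/P$. So $e$ takes positive integer values on $M^\rs$, which is a nonempty open subset of the irreducible variety $M$. Hence $e$ is a nonzero constant on $M$. It is constant on $G$-orbit closures, so by Proposition~\ref{p:pairs}(4) it vanishes at no point of $\frC_G(c)$. Thus $e$ is invertible in $\cO(\frC_G(c))$, and its inverse is $G$-invariant.

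\emph{Step 3: conclusion.} We have $\tau(p^*a)=ea$ for all $a\in A$. By Step 2, $p^*$ is injective, and there is a decomposition of $A$-modules
\[
R^{W_c}=p^*(A)\oplus Q,\qquad Q=R^{W_c}\cap\ker\tau .
\]
Inverting the invariant function $\delta$ commutes with taking cohomology and invariants. So by Lemma~\ref{l:generic}, $p^*$ becomes an isomorphism after inverting $\delta$, that is, $Q[\delta^{-1}]=0$. On the other hand, $R$ is free over the domain $\cO(T_c\times T_c)$, and the image of $\delta$ in this domain is nonzero because $M^\rs\ne\varnothing$. So $\delta$ acts injectively on $Q\subset R$. Hence $Q=0$.
\end{proof}

Taking cohomology in degree zero gives Corollary~\ref{c:intro classical} in the following explicit form.

\begin{cor}\label{c:classical}
For $\varphi\in\cO(\frC_G(c))^G$, the function $(s,t)\mapsto\varphi(sx_c,ty_c)$ on $S\times S$ descends to $T_c\times T_c$. This defines an isomorphism $\cO(\frC_G(c))^G\isom\cO(T_c\times T_c)^{W_c}$.
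\end{cor}

\section{Lie algebra variants}\label{s:lie}

In this section we prove Theorem~\ref{thm:intro lie}. The first part follows from the argument just given, and the second follows from the first by completion.

\subsection{The mixed case}

\begin{proof}[Proof of Theorem~\ref{thm:intro lie}(1)]
We have $\cC_{\frk,K}/K=\cL(\frk/K)$ naturally in $K$, and $\cC_{\frt,T}=\frt\times T\times\frt[-1]$. Let $\delta\in\cO(\frg)^G$ now denote the discriminant, and put
\[
A=\sH(\cL(\frg/G)),\qquad R=\sH(\cL(\frb/B)).
\]
The weight argument of Lemma~\ref{l:parabolic}, applied to the Koszul complex $\cO(\frb\times B)\otimes\Lambda^\bullet\frb^*$, shows that restriction identifies $R$ with $\cO(\frt\times T)\otimes\Lambda^\bullet\frt^*$. In particular $\delta$ acts injectively on $R$.

We have $\frg^\rs/G=\frt^\rs/N_G(T)$, and every point of $\frt^\rs$ has stabilizer $T$. Taking loop spaces gives $\cC^\rs_{\frg,G}/G=\cC^\rs_{\frt,T}/N_G(T)$. So $A\to R^W$ is an isomorphism after inverting $\delta$.

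Proposition~\ref{p:transfer} for the Grothendieck--Springer map gives an $A$-linear map $\tau:R\to A$. The function $\tau(1)$ equals $|W|$ on $\frt^\rs\times T$, and hence on $\frt\times T$. As in Proposition~\ref{p:pairs}(4), the orbit closure of a point $(X,g)$ of $\cC_{\frg,G}$ contains $(X_s,g_s)$. The centralizer of $X_s$ is a connected Levi subgroup, so $(X_s,g_s)$ is conjugate into $\frt\times T$. Thus $\tau(1)$ is a unit. Step 3 in the proof of Theorem~\ref{thm:main} now shows that $A\isom R^W$.
\end{proof}

\subsection{Pairs in the Lie algebra}

We recall a standard fact about completions.

\begin{lemma}\label{l:completion}
Let a reductive group $K$ act on an affine variety, and let $\frakm$ be the maximal ideal of a fixed point. For a finitely generated equivariant module $F$, the $\frakm^K$-adic completion of $F^K$ is $\varprojlim_n(F/\frakm^nF)^K$.
\end{lemma}

\begin{proof}
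By Hilbert's finiteness theorem, $\bigoplus_n(\frakm^nF)^K$ is a finitely generated module over the finitely generated algebra $\bigoplus_n(\frakm^n)^K$. If both have homogeneous generators in degrees at most $a$, with $a\ge1$, then
\[
(\frakm^{a(n+1)}F)^K\subset(\frakm^K)^nF^K\subset(\frakm^nF)^K .
\]
So the two filtrations of $F^K$ are cofinal. The lemma follows because taking invariants is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro lie}(2)]
Represent $\cO(\cC_{\frg,G})$ by the Koszul complex $\cO(G)\otimes\Sym^\bullet\frg^*\otimes\Lambda^\bullet\frg^*$. Give both copies of $\frg^*$ weight one. The differential preserves the weight, and the part of a fixed weight $d$ is a bounded complex of finitely generated equivariant $\cO(G)$-modules. The same holds for $T$. So the weight $d$ part of the quasi-isomorphism (1) is a map of complexes of finitely generated modules over $\cO(G)^G=\cO(T)^W$. It remains a quasi-isomorphism after completion at the image of $1$. By Lemma~\ref{l:completion} for $(G,G)$ and $(W,T)$, this completion amounts to replacing $\cO(G)$ and $\cO(T)$ by their completions at $1$ before taking invariants.

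On these completions write $g=\exp Y$. Then
\[
\Ad_gX-X=u(Y)[Y,X],\qquad u(Y)=\sum_{n\ge0}\frac{(\ad Y)^n}{(n+1)!}.
\]
The operator $u(Y)$ is invertible and $G$-equivariant, and for $Y\in\frt$ it is the identity on $\frt$. Applying its transpose to the exterior generators identifies the completed Koszul complex of $\Ad_gX-X$ with that of $[Y,X]$, compatibly with restriction to the torus. Hence the weight $d$ part of the map (2) is a quasi-isomorphism after completion at $Y=0$.

The map (2) respects a second grading, in which the coordinates of $Y$ and the exterior generators have degree one. The completed map is the direct product of the homogeneous components for this grading. So each component is a quasi-isomorphism. Taking the direct sum over both gradings proves (2).
\end{proof}

\begin{thebibliography}{BFPRW}

\bibitem[At]{At} M.~F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford \textbf{19} (1968), 113--140.

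\bibitem[BG]{BG} J.~C. Becker and D.~H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm and D.~Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. \textbf{235} (2024), 255--344.

\bibitem[BFN]{BFN} D.~Ben-Zvi, J.~Francis and D.~Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010), 909--966.

\bibitem[BN]{BN} D.~Ben-Zvi and D.~Nadler, \emph{Nonlinear traces}, arXiv:1305.7175.

\bibitem[BFPRW]{BFPRW} Yu.~Berest, G.~Felder, S.~Patotski, A.~C. Ramadoss and T.~Willwacher, \emph{Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism}, J. Eur. Math. Soc. \textbf{19} (2017), 2811--2893.

\bibitem[BRY]{BRY} Yu.~Berest, A.~C. Ramadoss and W.-K. Yeung, \emph{Representation homology of topological spaces}, Int. Math. Res. Not. (2022), 4093--4180.

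\bibitem[BFM]{BFM} A.~Borel, R.~Friedman and J.~W. Morgan, \emph{Almost commuting elements in compact Lie groups}, Mem. Amer. Math. Soc. \textbf{157} (2002), no.~747.

\bibitem[CN]{CN} T.-H. Chen and B.~C. Ng\^o, \emph{Invariant theory for the commuting scheme of symplectic Lie algebras}, arXiv preprint (2021).

\bibitem[DT]{DT} G.~Dhillon and J.~Taylor, \emph{Tame local Betti geometric Langlands}, arXiv preprint (2025).

\bibitem[Do]{Do} M.~Domokos, \emph{Vector invariants of a class of pseudoreflection groups and multisymmetric syzygies}, J. Lie Theory \textbf{19} (2009), 507--525.

\bibitem[GG]{GG} W.~L. Gan and V.~Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006), Art. ID 26439.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. \textbf{161} (2012), 2023--2111.

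\bibitem[Go]{Go} P.~Goyal, \emph{The commuting scheme of $\mathfrak g_2$ and a degree formula for commuting schemes}, arXiv:2610.05018.

\bibitem[Jo]{Jo} A.~Joseph, \emph{On a Harish-Chandra homomorphism}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 759--764.

\bibitem[LNY]{LNY} P.~Li, D.~Nadler and Z.~Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. (2) \textbf{200} (2024); arXiv:2301.02618.

\bibitem[SY]{SY} J.~Sempliner and X.~Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SXX]{SXX} L.~Song, X.~Xia and J.~Xu, \emph{A higher-dimensional Chevalley restriction theorem for orthogonal groups}, Adv. Math. \textbf{426} (2023); arXiv:2207.03147.

\bibitem[St]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc., no.~80 (1968).

\bibitem[TV]{TV} B.~To\"en and G.~Vezzosi, \emph{Chern character, loop spaces and derived algebraic geometry}, Algebraic Topology, Abel Symp. \textbf{4}, Springer, 2009, 331--354.

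\bibitem[Va]{Va} F.~Vaccarino, \emph{Linear representations, symmetric products and the commuting scheme}, J. Algebra \textbf{317} (2007), 634--641.

\end{thebibliography}

\end{document}
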